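\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\pl}{\partial}
\newcommand{\gm}{\gamma}
\newcommand{\lm}{\lambda}
\newcommand{\z}{\zeta}
\newcommand{\eps}{\epsilon}
\newcommand{\ve}{\varepsilon}
\newcommand{\bom}{\boldsymbol{\omega}}
\newcommand{\dvg}{\operatorname{div}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\osc}{\operatornamewithlimits{osc}}
\newcommand{\essup}{\operatornamewithlimits{ess\,sup}}
\newcommand{\essosc}{\operatornamewithlimits{ess\,osc}}

\begin{document}
\title[Optimal continuity for the Stefan problem]{The optimal modulus of continuity for the Stefan problem involving the $p$-Laplacian}
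\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all bounded weak solutions to the two-phase Stefan problem
\[
\pl_t\beta(u)-\Delta_p u\ni0,\qquad p>1,
\]
are continuous if and only if $p\ge\frac{2N}{N+1}$. For $\frac{2N}{N+1}<p<N$ the modulus of continuity is $|\ln r|^{-\sigma}$ with $\sigma=\frac{N(p-2)+p}{N-p}$. It becomes $(\ln|\ln r|)^{-1}$ at the lower endpoint and $\exp(-c\sqrt{|\ln r|})$ at the upper one. Examples show that all three moduli are optimal. The estimates hold for general diffusions, under growth and coercivity conditions only.
\end{abstract}
\maketitle

\section{Introduction}
A medium that melts and freezes at temperature zero, and conducts heat according to a power law, is described by
\begin{equation}\label{Eq:proto}
\pl_t\beta(u)-\dvg\big(|Du|^{p-2}Du\big)\ni0\quad\text{weakly in }E_T.
\end{equation}
In this equation $p>1$ and $E_T=E\times(0,T]$, with $E\subset\rr^N$ open. The graph $\beta$ is given by $\beta(s)=s$ for $s>0$, $\beta(0)=[-\nu,0]$ and $\beta(s)=s-\nu$ for $s<0$, where $\nu>0$ is the latent heat. We put
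\[
p_*=\frac{2N}{N+1},\qquad \lm=N(p-2)+p=(N+1)(p-p_*),\qquad \sigma=\frac{\lm}{N-p}\quad(p<N).
\]

The {\bf main result} of this paper determines both the range of $p$ in which bounded weak solutions are continuous, and their modulus of continuity. The range is $p\ge p_*$, and the modulus is
\begin{equation}\label{Eq:modulus}
\bom_c(r)=\begin{cases}
\big(\ln\ln\frac1r\big)^{-1}, & p=p_*,\\[3pt]
\big(\ln\frac1r\big)^{-\sigma}, & p_*<p<N,\\[3pt]
\exp\big(-c\sqrt{\ln\frac1r}\,\big), & p=N,\\[3pt]
r^c, & p>N,
\end{cases}
\end{equation}
for some $c>0$. When $N=1$ only the last line occurs. Apart from the value of $c$, none of the first three lines can be improved.

Continuity goes back to \cite{CE,DB82} for $p=2$ and to \cite{Urb} for $p>2$. For the one-phase problem with $p=2$ and $N\ge3$, Caffarelli and Friedman \cite{CF} obtained a logarithmic modulus with any exponent less than $\frac2{N-2}$. For the two-phase problem with $2\le p<N$, Baroni, Kuusi and Urbano \cite{BKU} obtained the exponent $\frac p{N+p}$ and conjectured it to be optimal. Better moduli were later found for $p\ge N$. The case $p=2$, $N\le2$ is treated in \cite{Liao2D}. Gianazza, Liao and Urbano \cite{GLU} proved a H\"older modulus for $p>\max\{2,N\}$, and the modulus $\exp(-c|\ln r|^{1/N})$ for $p=N\ge3$.

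The range $p<2$ was first addressed in \cite{HU}. The argument there has a gap, which was pointed out in \cite{Li}, where $p$ close to $2$ is treated. Our starting point is the theorem of Liao \cite{Liao}: for $p_*<p<2$, solutions with $\pl_tu\in L^2_{\loc}$ are continuous. His modulus is a triply iterated logarithm in general. It is logarithmic, with exponent $\frac{\lm}{4(N+p)}$, under additional assumptions that grant a comparison principle.

We remove these assumptions and the one on $\pl_tu$, and we reach the optimal exponent. We also prove continuity at $p=p_*$ and disprove it for $p<p_*$. The same proof covers $p\ge2$. It improves \cite{BKU} for $2\le p<N$ and \cite{GLU} for $p=N\ge3$. In particular, the classical two-phase Stefan problem in dimension $N\ge3$ has the optimal modulus $|\ln r|^{-2/(N-2)}$. This agrees with the melting rate of ice balls, found by Herrero and Vel\'azquez \cite{HV} and recently shown by Kriventsov and Weiss \cite{KW} to be universal in the radial class. See \cite{FRT} for melting rates of non-radial one-phase solutions.

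The exponent $\sigma$ has a simple origin. An ice ball of radius $R$ in water of temperature $\omega$ absorbs heat at the rate $\omega^{p-1}R^{N-p}$, so it survives for a time $\tau\approx\omega^{1-p}R^p$. Meanwhile the heat deficit $R^N$ spreads over a ball of some radius $\rho$ and cools it by some amount $d$, where $d\rho^N\approx R^N$ and $d^{2-p}\rho^p\approx\tau$. If $\lm>0$, this gives $d\approx\omega^{1+1/\sigma}$. One such reduction per dyadic scale produces \eqref{Eq:modulus}. If $\lm<0$, the deficit does not spread, and the ice can vanish in water that stays warm.

The proof follows this picture. Its first ingredient is a De Giorgi type lemma on the melting time scale $\omega^{1-p}R^p$, with a density threshold that does not depend on $\omega$ (Lemma~\ref{Lm:DG}). It does not bound $u$ away from zero. It says instead that the ice has disappeared. The second ingredient is an expansion of positivity with the sharp rate (Lemma~\ref{Lm:spread}). Several ideas here come from earlier work. Truncation of $u$ to a super-solution of a $p$-Laplace type equation is used in \cite{BKU,Liao}. Propagation of mass and comparison with a solution having zero lateral data appear in \cite{GLL,Liao}, and capacity estimates in \cite{GLL,Liao2D,GLU}.

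\subsection{Statement of the results}
We study the equation
\begin{equation}\label{Eq:main}
\pl_t\beta(u)-\dvg\A(x,t,u,Du)\ni0\quad\text{weakly in }E_T,
\end{equation}
where $\A$ is a Carath\'eodory function such that, for some $C_o,C_1>0$,
\begin{equation}\label{Eq:struct}
\A(x,t,u,\xi)\cdot\xi\ge C_o|\xi|^p,\qquad|\A(x,t,u,\xi)|\le C_1|\xi|^{p-1}.
\end{equation}
Nothing else is assumed on $\A$. We write $Q_R=B_R(x_o)\times(t_o-R^p,t_o]$.

\begin{theorem}\label{Thm:1}
Let $p>1$ and $p\ge p_*$. Let $u$ be a local weak solution to \eqref{Eq:main}--\eqref{Eq:struct} with $|u|\le M$. Then $u$ has a continuous representative. Moreover, there are $C,c>0$, depending only on $\{N,p,C_o,C_1,\nu,M\}$, such that
\[
\osc_{Q_r}u\le C\,\bom_c\Big(\frac rR\Big)\qquad\text{whenever }Q_R\subset E_T\text{ and }0<r\le\tfrac1{16}R.
\]
\end{theorem}

The next two theorems show that the modulus and the range of $p$ are both optimal, already for radial one-phase solutions of the prototype equation.

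\begin{theorem}\label{Thm:2}
Let $N\ge2$ and $p_*\le p\le N$. There are $C,c,r_o>0$, depending only on $\{N,p,\nu\}$, with the following property. For every $r\in(0,r_o)$ there is a weak solution $u$ to \eqref{Eq:proto} in $Q_1$ such that
\[
0\le u\le1\qquad\text{and}\qquad\osc_{Q_r}u\ge c\,\bom_C(r).
\]
\end{theorem}

\begin{theorem}\label{Thm:3}
Let $1<p<p_*$ and $M>0$. There is a weak solution $u$ to \eqref{Eq:proto} in $\rr^N\times\rr$, with $0\le u\le M$ and $\pl_tu\in L^2_{\loc}$, that has no continuous representative.
\end{theorem}

\begin{remark}
The solution in Theorem~\ref{Thm:2} depends on $r$; what is shown to be optimal is the a priori estimate of Theorem~\ref{Thm:1}. We do not identify the best constant $c$ in \eqref{Eq:modulus} when $p\ge N$.
\end{remark}

\subsection{Definition of solution}
A function
\[
u\in L^\infty_{\loc}(E_T)\cap L^p_{\loc}\big(0,T;W^{1,p}_{\loc}(E)\big)
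\]
is a local weak solution to \eqref{Eq:main} if there is a measurable $h:E_T\to[0,1]$, with $h=1$ on $[u<0]$ and $h=0$ on $[u>0]$, such that
\begin{equation}\label{Eq:weak}
\pl_t(u-\nu h)=\dvg\A(x,t,u,Du)\quad\text{in the sense of distributions.}
\end{equation}
Thus the enthalpy $H=u-\nu h$ is a selection of $\beta(u)$, and $h$ is the fraction of ice. We do not assume that $u$ has a time derivative, nor that it is a limit of solutions to regularized problems.

The class of equations \eqref{Eq:main}--\eqref{Eq:struct} is invariant under $(u,h)\mapsto(-u,1-h)$. It is also invariant under the scaling
\begin{equation}\label{Eq:scaling}
u\mapsto k^{-1}u(Rx,k^{2-p}R^pt),\qquad \nu\mapsto\nu/k.
\end{equation}

\section{Preliminaries}\label{S:2}
In this section $\gm$ and $c$ denote positive constants depending only on $\{N,p,C_o,C_1\}$, unless stated otherwise. We write $s_\pm=\max\{\pm s,0\}$ and omit $dx$ and $dt$. A cutoff function is a compactly supported Lipschitz function $\z=\z(x)$ with $0\le\z\le1$. We shall use the following consequence of the Sobolev inequality:
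\begin{equation}\label{Eq:FK}
\int|f|^p\le\gm\,\big|[f\ne0]\big|^{\frac pN}\int|Df|^p\qquad\text{for }f\in W^{1,p}(\rr^N).
\end{equation}

\subsection{Energy estimates}
The lack of a time derivative is handled by a known convexity argument, cf.~\cite{AL,Car}.

\begin{lemma}\label{Lm:chain}
Let $u$ be a local weak solution. Let $\phi$ be non-decreasing, Lipschitz and piecewise $C^1$, and let $\Phi'=\phi$. Then, in the sense of distributions,
\[
\pl_t\big[\Phi(u)-\nu\phi(0)h\big]=\dvg\big(\phi(u)\A\big)-\phi'(u)\A\cdot Du.
\]
\end{lemma}
\begin{proof}
The function $J(H)=\Phi(0)+\int_0^H\phi\circ\beta^{-1}$ is convex. At $H=u-\nu h$ we have $J(H)=\Phi(u)-\nu\phi(0)h$ and $J'(H)=\phi(u)$. If the superscript $\tau$ denotes the shift $t\mapsto t+\tau$, then
\[
\phi(u)(H^\tau-H)\le J(H^\tau)-J(H)\le\phi(u^\tau)(H^\tau-H).
\]
By \eqref{Eq:weak}, $H^\tau-H=\dvg\int_t^{t+\tau}\A$. Multiply by $\varphi/\tau$, where $0\le\varphi\in C_o^\infty$, integrate, and let $\tau\downarrow0$. Both outer terms tend to $-\iint\A\cdot D(\phi(u)\varphi)$, and the middle one tends to $-\iint J(H)\pl_t\varphi$.
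\end{proof}

We call a bounded function $v\in L^p_tW^{1,p}_x$ a \emph{super-solution} if there is a measurable vector field $\mathbf B$ with
\begin{equation}\label{Eq:super}
\pl_tv\ge\dvg\mathbf B,\qquad\mathbf B\cdot Dv\ge C_o|Dv|^p,\qquad|\mathbf B|\le C_1|Dv|^{p-1}.
\end{equation}
Taking $\phi(s)=\min\{js_+,1\}$ in Lemma~\ref{Lm:chain} and letting $j\to\infty$, we find
\begin{equation}\label{Eq:plus}
\pl_tu_+\le\dvg\big(\chi_{[u>0]}\A\big).
\end{equation}
Hence $\mu-u_+$ is a super-solution for every constant $\mu$. By symmetry, so is $\mu-u_-$.

\begin{proposition}\label{Prop:energy}
Let $u$ be a weak solution in $B\times(t_*,0)$ and let $\z$ be a cutoff function in $B$. For $k>0$ put $z=(k-u_+)_+$, and define
\[
F(t)=\int_{B\times\{t\}}(u_-+\nu h)\z^p+pC_1\int_t^0\!\!\int_B|Du_-|^{p-1}\z^{p-1}|D\z|.
\]
Then for all $s<t$ outside a null set we have $F(t)\le F(s)$ and
\begin{align}
\int_Bu_-^2\z^p\Big|_s^t+C_o\int_s^t\!\!\int_B|Du_-|^p\z^p&\le\gm\int_s^t\!\!\int_Bu_-^p|D\z|^p,\label{Eq:E1}\\
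\int_Bz^2\z^p\Big|_s^t+C_o\int_s^t\!\!\int_B|Dz|^p\z^p&\le\gm\int_s^t\!\!\int_Bz^p|D\z|^p+2k\big(F(s)-F(t)\big).\label{Eq:E2}
\end{align}
\end{proposition}
\begin{proof}
Subtracting \eqref{Eq:weak} from \eqref{Eq:plus} gives $\pl_t(u_-+\nu h)\le-\dvg(\chi_{[u\le0]}\A)$, and $|\chi_{[u\le0]}\A|\le C_1|Du_-|^{p-1}$. Testing with $\z^p$ yields $F(t)\le F(s)$.

For \eqref{Eq:E1}, use Lemma~\ref{Lm:chain} with $\phi(s)=-s_-$, test with $\z^p$, and apply Young's inequality. For \eqref{Eq:E2}, do the same with $\phi(s)=-(k-s_+)_+$. In this case
\[
\Phi(u)-\nu\phi(0)h=\tfrac12z^2+k(u_-+\nu h),\qquad|\phi(u)\A|\le C_1z|Dz|^{p-1}+kC_1|Du_-|^{p-1},
\]
and the two terms containing the factor $k$ make up $k(F(s)-F(t))$.
\end{proof}

\subsection{A De Giorgi type lemma}
In the next lemma the height of the cylinder equals the latent heat. The essential point is that $\eps$ does not depend on it.

\begin{lemma}\label{Lm:DG}
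Let $p>1$. There is $\eps\in(0,\frac12)$, depending only on $\{N,p,C_o,C_1\}$, with the following property. Let $u\ge-1$ be a weak solution with latent heat $\nu=L\ge2$ in $Q=B_2\times(-L,0)$. If
\[
\big|[u<1]\cap Q\big|\le\eps|Q|,
\]
then $h=0$ a.e.\ in $B_1\times(-\frac12L,0)$.
\end{lemma}
\begin{proof}
Put $g=h+u_-/L$, so that $u_-^2\le\chi_{[u<0]}\le g\le2\chi_{[u\le0]}$. For a cutoff function $\z$ and a time $s$, let
\[
X=\int_{B_2\times\{s\}}g\z^p+\int_s^0\!\!\int u_-^p|D\z|^p.
\]
Proposition~\ref{Prop:energy} and H\"older's inequality give, for a.e.\ $s<t$,
\begin{gather}
\int_s^0\!\!\int|Du_-|^p\z^p\le\gm X,\label{Eq:D1}\\
L\int_{B_2\times\{t\}}g\z^p\le F(t)\le L\int_{B_2\times\{s\}}g\z^p+\gm X^{1-\frac1p}\Big(\int_s^0\!\!\int\chi_{[u<0]}|D\z|^p\Big)^{\frac1p}.\label{Eq:D2}
\end{gather}

Let $\ell=\lfloor L/2\rfloor\ge L/4$. For $1\le i\le\ell$ and $n\ge0$ define
\begin{gather*}
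I_i=(i-L-1,\,i-L),\qquad I_i^n=\big(i-L-\tfrac12-2^{-n-2},\,i-L\big),\\
k_n=\tfrac12+2^{-n-1},\qquad B^n=B_{1+2^{-n-1}}.
\end{gather*}
All these intervals lie in $(-L,-\frac12L)$. We shall construct numbers $y_n\to0$ and sets $\mathcal G_n\subset\{1,\dots,\ell\}$, with $\#\mathcal G_n\ge(\frac14+2^{-n-2})\ell$, such that
\begin{align}
\big|[u<k_n]\cap(B^n\times I_i^n)\big|&\le y_n\quad\text{for all }i\in\mathcal G_n,\label{Eq:Ha}\\
\int_{B^n\times\{t\}}g&\le y_n\quad\text{for a.e. }t\in(t_n,0).\label{Eq:Hb}
\end{align}
Here $t_n$ is the left endpoint of the earliest interval $I_i^n$ with $i\in\mathcal G_n$. Since $t_n<-\frac12L$, the lemma follows from \eqref{Eq:Hb}.

Let $\mathcal G_0$ be the set of those $i$ for which $|[u<1]\cap(B_2\times I_i)|\le8\eps|B_2|$. By Chebyshev's inequality, $\#\mathcal G_0\ge\ell/2$. For the least $i\in\mathcal G_0$, pick $s\in I_i\setminus I_i^0$ with $|[u(\cdot,s)<1]\cap B_2|\le\gm\eps$. If $\z=1$ on $B^0$, then $X\le\gm\eps L$. So \eqref{Eq:D2} shows that \eqref{Eq:Ha}--\eqref{Eq:Hb} hold for $n=0$ with $y_0=\gm\eps$.

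Suppose that they hold for some $n$, with $y:=y_n\le1$. We write $\lesssim$ for an inequality up to a factor $\gm^{n+1}$. Fix cutoff functions $\z_1,\z_2,\z_3$ in $B^n$ with $|D\z_j|\lesssim1$, such that $\z_j=1$ on the support of $\z_{j+1}$ and $\z_3=1$ on $B^{n+1}$.

\emph{Step 1: the solid phase.} Apply \eqref{Eq:D1}--\eqref{Eq:D2} with $\z_1$ and $s\downarrow t_n$. By \eqref{Eq:Hb} we have $X\lesssim Ly$. Hence the function $F$ associated with $\z_1$ satisfies $0\le F\lesssim Ly$ in $(t_n,0)$. Moreover, $[u(\cdot,t)<0]\cap B^n$ has measure at most $y$ for a.e.\ $t>t_n$. Thus \eqref{Eq:FK} gives
\begin{equation}\label{Eq:D3}
\int_{t_n}^0\!\int(u_-\z_1)^p\le\gm y^{\frac pN}\int_{t_n}^0\!\int|D(u_-\z_1)|^p\lesssim Ly^{1+\frac pN}.
\end{equation}

\emph{Step 2: selection of intervals.} Since $F$ is monotone, the sum of its essential oscillations over the disjoint intervals $I_i^n$, $i\in\mathcal G_n$, is $\lesssim\ell y$. After removing at most $2^{-n-3}\ell$ indices from $\mathcal G_n$, we are therefore left with a set $\mathcal G_{n+1}$ such that
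\[
\essosc_{I_i^n}F\lesssim y\qquad\text{for all }i\in\mathcal G_{n+1}.
\]

\emph{Step 3: the liquid phase.} Let $i\in\mathcal G_{n+1}$. Split $I_i^n\setminus I_i^{n+1}$ into its earlier half $I'$ and its later half $I''$, and put $I=I''\cup I_i^{n+1}$. By \eqref{Eq:Ha} there is $s\in I'$ with $|[u(\cdot,s)<k_n]\cap B^n|\lesssim y$. Then \eqref{Eq:E2} and Step 2 yield, for $z=(k_n-u_+)_+\le\chi_{[u<k_n]}$,
\[
\essup_{t\in I}\int z^2\z_1^p+\int_I\!\int|Dz|^p\z_1^p\lesssim y.
\]
Consequently, $\tilde z=(z-2^{-n-3})_+\z_2$ satisfies $|[\tilde z(\cdot,t)\ne0]|\lesssim y$ for a.e.\ $t\in I$, and $\int_I\int|D\tilde z|^p\lesssim y$. Also $\tilde z\ge2^{-n-3}$ where $u<k_{n+1}$ and $\z_2=1$. By \eqref{Eq:FK},
\begin{equation}\label{Eq:D4}
\big|[u<k_{n+1}]\cap([\z_2=1]\times I)\big|\lesssim y^{1+\frac pN}.
\end{equation}

\emph{Step 4: propagation to the top.} Let $i$ be the least element of $\mathcal G_{n+1}$. By \eqref{Eq:D4} there is $s\in I''\subset(t_n,t_{n+1})$ with $\int g(\cdot,s)\z_3^p\lesssim y^{1+p/N}$. For this $s$ and $\z=\z_3$, we have $X\lesssim Ly^{1+p/N}$ by \eqref{Eq:D3}. Hence \eqref{Eq:D2} gives, for a.e.\ $t>t_{n+1}$,
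\[
L\int_{B^{n+1}\times\{t\}}g\lesssim Ly^{1+\frac pN}+\big(Ly^{1+\frac pN}\big)^{1-\frac1p}(Ly)^{\frac1p}\lesssim Ly^{1+\frac{p-1}N}.
\]

Thus \eqref{Eq:Ha}--\eqref{Eq:Hb} hold for $n+1$ with $y_{n+1}=\gm^{n+1}y_n^{1+(p-1)/N}$. If $\eps$ is small enough, this sequence stays below $1$ and tends to zero.
\end{proof}

\subsection{An auxiliary problem}
Every super-solution is a super-solution to some \emph{monotone} equation. For $p=2$ this is the familiar device of writing a flux as an elliptic matrix applied to the gradient, cf.~\cite{IS}.

\begin{lemma}\label{Lm:monotone}
Let $v$ and $\mathbf B$ satisfy \eqref{Eq:super}. There is a Carath\'eodory function $\mathbf a(x,t,\xi)$, monotone in $\xi$, such that
\[
\mathbf a(x,t,Dv)=\mathbf B,\qquad\mathbf a(x,t,\xi)\cdot\xi\ge c|\xi|^p,\qquad|\mathbf a(x,t,\xi)|\le\gm|\xi|^{p-1}.
\]
\end{lemma}
\begin{proof}
Where $Dv=0$, take $\mathbf a=|\xi|^{p-2}\xi$. Elsewhere put $\mathbf e=Dv/|Dv|$ and $\mathbf b=\mathbf B/|Dv|^{p-1}$, so that $C_o\le\mathbf b\cdot\mathbf e\le|\mathbf b|\le C_1$. Let $\mathbf a$ be the $\xi$-gradient of the convex, $p$-homogeneous $C^1$ function
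\[
\mathcal F(\xi)=\tfrac1p(\mathbf b\cdot\mathbf e)^{1-p}|\mathbf b\cdot\xi|^p+\tfrac1p|\xi'|^p,\qquad\xi'=\xi-(\xi\cdot\mathbf e)\mathbf e.
\]
Then $\mathbf a(Dv)=\mathbf B$, and the upper bound is clear. The lower bound follows from $\mathbf a\cdot\xi=p\mathcal F$ and $C_o|\xi\cdot\mathbf e|\le|\mathbf b\cdot\xi|+C_1|\xi'|$.
\end{proof}

From now on in this section $p\ge p_*$, so that $W^{1,p}_o\subset L^2$ on balls. Let $v\ge0$ be a super-solution in $B_\Gamma\times(-L,0)$, with $\Gamma\ge2$, and extend $\mathbf a$ by $|\xi|^{p-2}\xi$ for $t>0$. For a measurable set $G\subset[v\ge1]\cap(B_2\times(-L,0))$, consider
\begin{equation}\label{Eq:aux}
\begin{cases}
\pl_tw-\dvg\mathbf a(x,t,Dw)=\chi_G\min\{1,(1-w)_+\}&\text{in }B_\Gamma\times(-L,\infty),\\
w=0&\text{on the parabolic boundary.}
\end{cases}
\end{equation}
The theory of monotone operators \cite[Chapter~2]{Lions} provides a unique solution $w\in C_tL^2_x\cap L^p_tW^{1,p}_{o,x}$. Testing with $w_-$ and $(w-1)_+$ shows that $0\le w\le1$. We call $m=\iint_G(1-w)$ the \emph{mass} of $w$. Testing with $\phi(w)$, where $\phi$ is non-decreasing and Lipschitz with $\phi(0)=0$, gives
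\begin{equation}\label{Eq:mass}
\iint\phi'(w)|Dw|^p\le\gm m\,\phi(1)\qquad\text{and}\qquad\sup_t\int w(\cdot,t)\le m.
\end{equation}
The second inequality is obtained by letting $\phi\to\chi_{(0,\infty)}$.

\begin{lemma}\label{Lm:aux}
We have $w\le v$ for $t<0$, and $m\ge c|G|/P(\Gamma)$, where
\[
P(\Gamma)=1\ \text{ if }p<N,\qquad P(\Gamma)=(\ln\Gamma)^{N-1}\ \text{ if }p=N,\qquad P(\Gamma)=\Gamma^{p-N}\ \text{ if }p>N.
\]
Every smaller positive mass can be obtained by replacing $G$ with $G\cap[t<t']$ for a suitable $t'$.
\end{lemma}
\begin{proof}
The function $(w-v)_+$ vanishes on $G$, and it lies between $0$ and $w$. Use it to test the difference of \eqref{Eq:aux} and \eqref{Eq:super}; this is justified by the right-hand convexity inequality in the proof of Lemma~\ref{Lm:chain}. By the monotonicity of $\mathbf a$, the integral $\int(w-v)_+^2$ is non-increasing in time. It tends to zero as $t\downarrow-L$, so $w\le v$.

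Integration along rays and H\"older's inequality give $\int_{B_2}f^p\le\gm P(\Gamma)\int|Df|^p$ for $0\le f\in W_o^{1,p}(B_\Gamma)$. Hence, by Young's inequality and \eqref{Eq:mass},
\[
|G|=m+\iint_Gw\le m+\tfrac12|G|+\gm\iint_Gw^p\le\tfrac12|G|+\gm P(\Gamma)m.
\]
Finally, by uniqueness, replacing $G$ with $G\cap[t<t']$ does not change $w$ before the time $t'$. So the new mass varies continuously between $0$ and $m$.
\end{proof}

\subsection{Expansion of positivity}
We recall two known facts on bounded weak solutions $w$ to equations $\pl_tw=\dvg\A(x,t,w,Dw)$ with the structure \eqref{Eq:struct}. They hold for all $p>1$.

\smallskip
\noindent(H) \emph{H\"older continuity} \cite[Chapters~III--IV]{DB}. If $|w|\le M$ in $Q_\rho$, then $\osc_{Q_r}w\le C(r/\rho)^{\alpha_o}$ for $r<\rho$. The constants $C,\alpha_o>0$ depend only on $\{N,p,C_o,C_1,M\}$.

\smallskip
\noindent(E) \emph{Expansion of positivity} \cite[Chapter~4, \S\S2, 4, 5]{DGV}. There is $n_o=n_o(N)\ge2$ such that for each $\alpha\in(0,1)$ there are $b>0$ and $\eta\in(0,1)$, depending only on $\{N,p,C_o,C_1,\alpha\}$, with the following property. Let $w\ge0$ be a solution in $B_{n_o\rho}(y)\times(s_o,\infty)$, and let $s>s_o$ and $k>0$. If $|[w(\cdot,s)\ge k]\cap B_\rho(y)|\ge\alpha|B_\rho|$, then
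\[
w(\cdot,s+bk^{2-p}\rho^p)\ge\eta k\quad\text{in }B_{2\rho}(y).
\]

At the cost of reducing $\eta$, one may replace $b$ by any number in a given compact subset of $(0,b]$ if $p<2$, or of $[b,\infty)$ if $p\ge2$. For $p\ne2$ this follows by lowering $k$, and for $p=2$ from the parabolic Harnack inequality.

The next lemma measures the effect of a unit-sized region in which a super-solution is large for a long time.

\begin{lemma}\label{Lm:spread}
Let $p\ge p_*$ and $\eps\in(0,1)$. There are positive constants $c_1,c_2,c_3$ and $L_o\ge2$, depending only on $\{N,p,C_o,C_1,\eps\}$, with the following property. For $L\ge L_o$ put
\[
\delta(L)=\begin{cases}e^{-c_1L},&p=p_*,\\ c_1L^{-1/\sigma},&p_*<p<N,\\ c_1/\ln L,&p=N,\\ c_1,&p>N,\end{cases}
\qquad
\Gamma(L)=\begin{cases}c_2e^{c_3L},&p=p_*,\\ c_2\big(L\,\delta(L)^{p-2}\big)^{1/p},&p>p_*.\end{cases}
\]
Then $\delta(L)\le1$ and $\Gamma(L)\ge2$. Moreover, if $v\ge0$ is a super-solution in $B_{\Gamma(L)}\times(-L,0)$ and
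\[
\big|[v\ge1]\cap(B_2\times(-L,0))\big|\ge\eps|B_2|L,
\]
then
\[
v\ge\delta(L)\quad\text{a.e.\ in }B_{\Gamma(L)/(n_o+1)}\times\big(-\tfrac14\eps L,0\big).
\]
\end{lemma}
\begin{proof}
In this proof $\gm$ and $c$ may also depend on $\eps$, and $L$ is taken as large as needed. Divide $(-L,-\frac12\eps L)$ into $j_*$ intervals of equal length $\tau$. We take $j_*=1$ if $p<2$, and choose $j_*$ below if $p\ge2$. For one of these intervals, say $(t_o-\tau,t_o)$, the set
\[
G=[v\ge1]\cap\big(B_2\times(t_o-\tau,t_o)\big)
\]
has measure at least $\frac12\eps|B_2|\tau$. By Lemma~\ref{Lm:aux}, for any prescribed $m$ with
\begin{equation}\label{Eq:admissible}
0<m\le c\,\tau/P(\Gamma)
\end{equation}
there is a solution $w\le v$ to \eqref{Eq:aux} of mass $m$, whose source is concentrated on $G$. It suffices to bound $w$ from below.

\smallskip
\emph{The case $p>p_*$.} Let $\delta_o(L)$ be the function $\delta(L)$ with $c_1=1$. With constants $R_o\ge1$ and $c_o\in(0,1)$ to be chosen, set
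\[
d=c_o\delta_o(L),\qquad\rho=(\tau d^{p-2})^{1/p},\qquad m=d\rho^N,\qquad\Gamma=(n_o+1)R_o\rho.
\]
Note that $\rho\to\infty$ as $L\to\infty$. Assume \eqref{Eq:admissible} for the moment, and let
\[
W(y,s)=d^{-1}w(\rho y,t_o+\tau s).
\]
This function solves an equation of the same structure, and it vanishes at $s=-1$. Its source has total mass $1$ and is supported in $\overline{B}_{2/\rho}\times[-1,0]$. By \eqref{Eq:mass},
\[
\sup_s\int W\le1,\qquad\iint|D\min\{W,k\}|^p\le\gm k\quad\text{for all }k>0.
\]

We now argue as in the theory of measure data \cite{BG}. At each time, the function $\min\{(W-\frac k2)_+,\frac k2\}$ vanishes outside a set of measure at most $2/k$. So \eqref{Eq:FK} bounds the space-time measure of $[W>k]$:
\begin{equation}\label{Eq:weakLq}
|[W>k]|\le\gm k^{1-p-\frac pN}=\gm k^{-1-\frac\lm N}.
\end{equation}
Next, $|[|DW|>l]|\le\gm kl^{-p}+|[W>k]|$. The choice $k=l^{N/(N+1)}$ gives
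\[
|[|DW|>l]|\le\gm l^{-q},\qquad q=\tfrac{N+\lm}{N+1}=p-1+\tfrac1{N+1}.
\]
It follows that
\[
\frac1{R_o}\int_{-1}^1\int_{B_{R_o}}|DW|^{p-1}\le\frac{\gm}{R_o}|B_{R_o}|^{1-\frac{p-1}q}=\gm R_o^{-\frac\lm{N+\lm}}.
\]
Test the equation with a cutoff function in $B_{R_o}$ that equals $1$ on $B_{R_o/2}\supset B_{2/\rho}$. Since $\lm>0$, we can fix $R_o$ so large that
\[
\int_{B_{R_o}}W(\cdot,s)\ge\tfrac12\qquad\text{for }0\le s\le1.
\]
The integral $\int(W-K)_+$ is non-increasing for $s\ge0$. By \eqref{Eq:weakLq} it is at most $\gm K^{-\lm/N}$ for $s\ge\eps/8$. Fix $K$ so that this bound is at most $\frac14$. Then $\int_{B_{R_o}}\min\{W,K\}\ge\frac14$, and with $k_o=1/(8|B_{R_o}|)$ we obtain
\begin{equation}\label{Eq:measure}
\big|[W(\cdot,s)\ge k_o]\cap B_{R_o}\big|\ge\frac1{8K}\qquad\text{for }\tfrac18\eps\le s\le1.
\end{equation}
The constants $R_o,K,k_o$ do not depend on $j_*$, $c_o$ or $L$. Let $s_*=bk_o^{2-p}R_o^p$ be the waiting time that (E) associates with \eqref{Eq:measure}.

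If $p<2$, the times $t\in(-\frac14\eps L,0)$ correspond to values $s\in[\frac14\eps,1]$. We reach each of them from \eqref{Eq:measure} by (E), with the waiting time $\min\{s_*,\frac18\eps\}$. If $p\ge2$, they correspond to values $s\in[\frac14\eps j_*,2j_*]$. We fix $j_*$ with $\frac14\eps j_*\ge1+s_*$ and apply (E) starting from $s=1$. In both cases,
\[
w\ge c\,d\quad\text{in }B_{R_o\rho}\times\big(-\tfrac14\eps L,0\big).
\]

It remains to choose $c_o$ so that \eqref{Eq:admissible} holds. We have
\[
m/\tau=d^{p-1}\rho^{N-p}=d^{\frac\lm p}\tau^{\frac{N-p}p}.
\]
If $p<N$, this is at most $c_o^{\lm/p}$. If $p=N$, it equals $(c_o/\ln L)^{N-1}$, and $\Gamma\le L$ for large $L$. If $p>N$, then $mP(\Gamma)/\tau=c_o^{p-1}((n_o+1)R_o)^{p-N}$. So a small $c_o$ works in every case.

\smallskip
\emph{The case $p=p_*$.} Now $N\ge2$, $p<2$ and $t_o=-\frac12\eps L$. We also have
\[
N(2-p)=p,\qquad(N-1)(2-p)=2(p-1).
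\]
Take $m=cL$ as allowed by \eqref{Eq:admissible}; we may assume $m\ge2|B_1|$. Let $r=e^{c_3L}$ and $\Gamma=(n_o+1)r$, and put
\[
\z(x)=\min\Big\{1,\frac{(\ln(r/|x|))_+}{\ln(r/2)}\Big\},\qquad\text{so that}\quad\int|D\z|^N\le\gm(\ln r)^{1-N}.
\]
From \eqref{Eq:mass} with $\phi(w)=\ln(1+r^Nw)$, and from H\"older's inequality, we get
\begin{gather*}
\iint\frac{|Dw|^p}{w+r^{-N}}\le\gm m\ln r,\\
\int(w+r^{-N})^{p-1}|D\z|^p\le(2m)^{p-1}\Big(\int|D\z|^N\Big)^{2-p}\le\gm m^{p-1}(\ln r)^{-2(p-1)}.
\end{gather*}
Another application of H\"older's inequality gives
\[
\int_{-L}^0\int|Dw|^{p-1}|D\z|\le\gm m\big(Lm^{p-2}(\ln r)^{1-p}\big)^{\frac1p}\le\gm m\,c_3^{-\frac{p-1}p}.
\]
Test \eqref{Eq:aux} with $\z$ and fix $c_3$ large. We find $\int_{B_r}w(\cdot,t)\ge\frac12m\ge|B_1|$ for $t_o\le t\le0$.

Let $t\in[t_o+1,0]$. There is then a point $x_t\in\overline B_r$ with $w(x_t,t)\ge r^{-N}$. By (H), $w(\cdot,t)\ge k:=\frac12r^{-N}$ in the ball of radius $2^{-j}r$ about $x_t$, for an integer $j\le\gm\ln r$ that does not depend on $t$. Apply (E) successively with the radii $2^{i-j}r$ and the levels $\eta^ik$, for $i=0,\dots,j$. The total waiting time is independent of $t$ and equals
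\[
t_*=\sum_{i=0}^jb(\eta^ik)^{2-p}(2^{i-j}r)^p\le\gm k^{2-p}r^p\le\gm.
\]
Therefore $w(\cdot,t+t_*)\ge\eta^{j+1}k\ge r^{-\gm}$ in $B_{2r}(x_t)\supset B_r$. For large $L$ the times $t+t_*$ cover $(-\frac14\eps L,0)$, and $r^{-\gm}=e^{-c_1L}$ with $c_1=\gm c_3$.
\end{proof}

\section{Proof of Theorem~\ref{Thm:1}}
In this section the constants may also depend on $\nu$ and $M$. By translation and \eqref{Eq:scaling} with $k=1$, it is enough to prove the following proposition. Indeed, since it applies at every vertex, it also provides the continuous representative.

\begin{proposition}\label{Prop:osc}
Let $p\ge p_*$ and let $u$ be a local weak solution in $Q_1$ with $|u|\le M$. Then $\essosc_{Q_r}u\le C\bom_c(r)$ for $0<r\le\frac1{16}$.
\end{proposition}

Take $\eps$ from Lemma~\ref{Lm:DG}, and the corresponding $L_o$, $\delta$, $\Gamma$ from Lemma~\ref{Lm:spread}. Define
\begin{gather*}
\omega_0=2M,\qquad\xi=\min\Big\{\frac18,\frac\nu{L_o\omega_0}\Big\},\\
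k_n=\xi\omega_n,\qquad L_n=\frac\nu{k_n},\qquad\omega_{n+1}=\big(1-\xi\delta(L_n)\big)\omega_n.
\end{gather*}
Then $L_o\le L_n\le L_{n+1}\le\frac87L_n$. With $R_n=\vartheta^nR_0$, introduce the cylinders
\[
\mathcal Q_n=B_{\Gamma(L_n)R_n}\times\big(-\nu k_n^{1-p}R_n^p,0\big).
\]
We fix $R_0$ so that $\mathcal Q_0\subset Q_{1/2}$.

The ratio $\Gamma(L_{n+1})/\Gamma(L_n)$ is bounded. For $p>p_*$ this is clear. For $p=p_*$ it follows from $L_{n+1}-L_n\le L_n\delta(L_n)\le C$. Hence we can fix $\vartheta\in(0,1)$, independent of $n$, such that
\begin{equation}\label{Eq:nested}
\mathcal Q_{n+1}\subset B_{\Gamma(L_n)R_n/(n_o+1)}\times\big(-\tfrac14\eps\nu k_n^{1-p}R_n^p,0\big).
\end{equation}
Since $k_n\le k_0$, there is also $c_*\in(0,1)$ such that, for all $n$ and up to the top time level,
\begin{equation}\label{Eq:inner}
Q_{c_*R_n}\subset B_{R_n}\times\big(-\tfrac12\nu k_n^{1-p}R_n^p,0\big)\subset\mathcal Q_n.
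\end{equation}

\subsection{Reduction of oscillation}
Suppose that
\begin{equation}\label{Eq:ind}
\essup_{\mathcal Q_n}u_++\essup_{\mathcal Q_n}u_-\le\omega_n.
\end{equation}
We claim that either \eqref{Eq:ind} holds for $n+1$, or $h$ is constant in $Q_{c_*R_n}$.

Rescale by \eqref{Eq:scaling} with $k=k_n$ and $R=R_n$, keeping the name $u$, and write $L=L_n$. The latent heat becomes $L$, and $\mathcal Q_n$ becomes $B_{\Gamma(L)}\times(-L,0)$. Let $\mu^\pm$ be the essential suprema of $u_\pm$ in this cylinder, so that $\mu^++\mu^-\le1/\xi$. To obtain \eqref{Eq:ind} for $n+1$, we must lower this bound by $\delta(L)$ in the cylinder on the right of \eqref{Eq:nested}.

By symmetry we may assume $\mu^-\le\mu^+$. If $\mu^+<2$, then $\mu^++\mu^-<4\le1/\xi-\delta(L)$ and we are done. So let $\mu^+\ge2$, and put $Q=B_2\times(-L,0)$. There are three cases.
\begin{enumerate}
\item Suppose $|[u<1]\cap Q|>\eps|Q|$. The non-negative super-solution $v=\mu^+-u_+$ is at least $1$ on $[u<1]$. By Lemma~\ref{Lm:spread}, $u_+\le\mu^+-\delta(L)$ in the required cylinder.
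\item Suppose $|[u<1]\cap Q|\le\eps|Q|$ and $\mu^->1$. The non-negative super-solution $v=\mu^--u_-$ is at least $1$ on $[u\ge1]$, a set that occupies more than half of $Q$. By Lemma~\ref{Lm:spread}, $u_-\le\mu^--\delta(L)$ in the required cylinder.
\item Suppose $|[u<1]\cap Q|\le\eps|Q|$ and $\mu^-\le1$. By Lemma~\ref{Lm:DG}, $h=0$ in $B_1\times(-\frac12L,0)$.
\end{enumerate}
In view of \eqref{Eq:inner}, the claim is proved.

\subsection{The induction}
Inequality \eqref{Eq:ind} holds for $n=0$. Fix $j\ge1$. If it holds for $n=j$, then the oscillation of $u$ in $Q_{c_*R_j}$ is at most $\omega_j$. Otherwise $h$ is constant in $Q_{c_*R_n}$ for some $n<j$. Then $\pl_tu=\dvg\A$ in $Q_{c_*R_j}$, so $u\in C_{\loc}(L^2_{\loc})$ there and (H) applies. In either case,
\begin{equation}\label{Eq:final}
\essosc_{Q_{c_*R_{2j}}}u\le\max\big\{\omega_j,\,C\vartheta^{\alpha_oj}\big\}.
\end{equation}

\subsection{Derivation of the modulus of continuity}
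In the four cases of \eqref{Eq:modulus}, let $\Lambda(L)$ be respectively
\[
e^{c_1L},\qquad L^{1/\sigma},\qquad(\ln L)^2,\qquad\ln L.
\]
Since $L_{n+1}\ge L_n(1+\xi\delta(L_n))$, in each case $\Lambda(L_{n+1})-\Lambda(L_n)\ge c>0$. Hence $\Lambda(L_j)\ge cj$. For $j\ge2$, the number $\omega_j=\nu/(\xi L_j)$ is therefore bounded respectively by
\[
\frac C{\ln j},\qquad Cj^{-\sigma},\qquad Ce^{-c\sqrt j},\qquad Ce^{-cj}.
\]
For small $r$, let $j$ be the largest integer with $r\le c_*R_{2j}$. Then $j\ge c\ln\frac1r$, and \eqref{Eq:final} gives the assertion. The remaining values of $r$ are covered by enlarging $C$. This proves Proposition~\ref{Prop:osc}, and with it Theorem~\ref{Thm:1}.\qed

\section{Optimality}
In this section $N\ge2$ and $1<p\le N$, and the constants depend only on $\{N,p,\nu\}$.

\subsection{A self-similar profile}
Put $\kappa=\frac{N-p}{p-1}$, and note that $N-\kappa=\frac\lm{p-1}$. For small $\ve>0$ and $y\ge1$, define $Z$ and $f$ by
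\[
Z'=\ve y^{N-\kappa-1}Z^{\frac1{p-1}},\quad Z(1)=1,\qquad f'=y^{-\kappa-1}Z^{\frac1{p-1}},\quad f(1)=0.
\]
We set $f=0$ for $y<1$. Since $y^{N-1}(f')^{p-1}=Z$, the function $f$, viewed as a radial function in $\rr^N$, satisfies
\begin{equation}\label{Eq:profile}
\Delta_pf=\ve yf'\quad\text{for }y>1,\qquad f'(1+)=1.
\end{equation}
Let $Y\in(2,\infty]$ be the supremum of those $y$ for which $2\ve\int_1^ys^{N-\kappa-1}\,ds\le2^{p-1}-1$. Up to $Y$ the function $Z$ exists and lies in $[1,2^{p-1}]$. Therefore
\begin{equation}\label{Eq:fbounds}
y^{-\kappa}\le yf'(y)\le2y^{-\kappa}\qquad\text{for }1<y<Y.
\end{equation}
For small $\ve$ we have
\begin{equation}\label{Eq:Y}
Y=\infty\ \text{ if }\lm<0,\qquad Y=e^{c/\ve}\ \text{ if }\lm=0,\qquad Y\approx\ve^{-\frac{p-1}\lm}\ \text{ if }\lm>0.
\end{equation}

\subsection{Proof of Theorem~\ref{Thm:3}}
We use a backward self-similar solution continued by a constant. Examples of this form are also constructed in \cite{Crit}, for doubly nonlinear equations.

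Here $\lm<0$. So $Y=\infty$, $\kappa>N$ and $0<f(\infty)\le2/\kappa$. Let $a=\nu\ve$, and for $t<0$ define
\[
R(t)=\big(p\ve a^{p-2}|t|\big)^{\frac1p},\qquad u=af\big(|x|/R(t)\big),\qquad h=\chi_{[|x|<R(t)]}.
\]
For $t\ge0$ set $u=af(\infty)$ and $h=0$. Then $0\le u\le M$ if $\ve$ is small. By \eqref{Eq:fbounds}, for $t<0$,
\[
\int_{\rr^N}|Du|^p\le\gm a^pR(t)^{N-p},\qquad\int_{\rr^N}|\pl_tu|^2\le\gm a^2|t|^{-2}R(t)^N.
\]
Both bounds are integrable near $t=0$, because $p<N$.

We have $R^{p-1}|R'|=\ve a^{p-2}$. So \eqref{Eq:profile} gives $\pl_tu=\Delta_pu$ for $|x|>R(t)$. On the sphere $|x|=R(t)$, the distribution $\Delta_pu$ has the surface density $(a/R)^{p-1}$, and $-\nu\pl_th$ has the surface density $\nu|R'|$. These agree by the choice of $a$. As $t\uparrow0$, we have $u\to af(\infty)$ and $h\to0$, boundedly and for every $x\ne0$. Thus no jump occurs at $t=0$, \eqref{Eq:weak} holds in all of $\rr^N\times\rr$, and $\pl_tu\in L^2_{\loc}$.

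Finally, the essential oscillation of $u$ equals $af(\infty)$ in every cylinder $Q_r$ with vertex at the origin.\qed

\subsection{Proof of Theorem~\ref{Thm:2}}
Let $p_*\le p\le N$. We melt an ice ball in water of small temperature $\eta\in(0,1)$, and bound the temperature from below by a barrier that follows the interface. For $p=2$, related speed bounds and barriers can be found in \cite{KP,KW}.

\emph{Step 1: the solution.} Consider \eqref{Eq:proto} in $B_2\times(0,\infty)$, with $u=\eta$ on $\pl B_2$ and with the initial enthalpy
\[
H_0=\eta\min\{1,(2|x|-1)_+\}-\nu\chi_{B_{1/2}}.
\]
A weak solution is obtained as a subsequential limit, as $\tau\to0$, of the implicit scheme
\[
H_n-\tau\Delta_pu_n=H_{n-1},\qquad H_n\in\beta(u_n),\qquad u_n-\eta\in W^{1,p}_o(B_2);
\]
see \cite{GM,AL}. It satisfies $\int_0^\infty\int|Du|^p<\infty$, and its enthalpy tends weakly to $H_0$ as $t\downarrow0$.

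We claim that $H_n$ is radially non-decreasing and $H_n=u_n-\nu\chi_{B_{S_n}}$, with $0\le u_n\le\eta$ and $S_n\le S_{n-1}$. Assume that $H_{n-1}$ is of this form. The function $u_n$ is the unique minimizer of a strictly convex, rotation invariant functional. So it is radial, and truncation shows that $0\le u_n\le\eta$. Its flux $j(s)=s^{N-1}|u_n'|^{p-2}u_n'$ satisfies
\[
\tau j'=s^{N-1}(H_n-H_{n-1}),\qquad j(0)=0,\qquad j(2)\ge0.
\]
On a maximal interval where $j<0$, the function $H_n-H_{n-1}$ is strictly decreasing. So $j$ cannot return to zero, which is absurd. Hence $u_n$ is non-decreasing, and its zero set is a possibly empty ball $\overline B_{S_n}$. In that ball $j=0$, so $H_{n-1}=H_n\le0$. This forces $S_n\le S_{n-1}$ and $H_n=-\nu$ in $B_{S_n}$, proving the claim.

By Helly's theorem, the limit satisfies $0\le u\le\eta$ and $h=\chi_{[|x|<S(t)]}$, with $S$ non-increasing. In particular $u=0$ for $|x|<S(t)$. The initial condition gives $S(0+)=\frac12$. Since $u=\eta$ on $\pl B_2$ and $\int_0^\infty\int|Du|^p<\infty$, we have $S(t)\to0$ as $t\to\infty$. By Theorem~\ref{Thm:1}, $u$ is continuous in the interior.

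\emph{Step 2: the speed of melting.} Apply Lemma~\ref{Lm:chain} with $\phi(u)=u+\eta$, and test with $\z^p$, where $\z$ is a cutoff function in $B_{S(s)}$. Young's inequality gives, for a.e.\ $s<t$,
\[
\eta\nu\int\big(1-h(\cdot,t)\big)\z^p\le\gm\eta^p(t-s)\int|D\z|^p.
\]
Hence there is a constant $K$ such that $(2S(s))^p\le K\eta^{p-1}(t-s)$ whenever $S(t)\le\frac12S(s)$.

Given a small $r$, put $\rho=r/5$ and $t_\rho=\sup\{t:S(t)\ge\rho\}<\infty$. Then $u(0,t_\rho)=0$. For $0\le t\le t_\rho$ define
\[
R(t)^p=\min\big\{1,\,(2\rho)^p+K\eta^{p-1}(t_\rho-t)\big\}.
\]
The bound just proved shows that $S\le R$ a.e.\ and $K\eta^{p-1}t_\rho\ge1$. Thus $R(0)=1$, and $t_\rho\ge1$ if $\eta$ is small. Moreover $R'\le0$, $R^{p-1}|R'|\le K\eta^{p-1}$ and $R\ge2\rho\ge r^2$.

\emph{Step 3: the barrier.} Now $Y<\infty$. Put $\theta=Yf'(Y)/f(Y)$, which is less than $1$ for small $\ve$. Redefine $f(y)=f(Y)(y/Y)^\theta$ for $y>Y$; the new function is $C^1$ across $y=Y$. Let
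\[
\Psi(x,t)=aR(t)^\theta f(y),\qquad y=\frac{|x|}{R(t)},\qquad a=\frac\eta{2f(Y)}.
\]
Then $\Psi\le af(Y)|x|^\theta\le\eta$ in $B_2$, and
\[
\pl_t\Psi=aR^{\theta-1}|R'|(yf'-\theta f).
\]
For $y>Y$ this vanishes, while $\Delta_p\Psi\ge0$ because $p\le N$. For $1<y<Y$, \eqref{Eq:profile} gives $\Delta_p\Psi=(aR^\theta)^{p-1}R^{-p}\ve yf'$. Consequently $\pl_t\Psi\le\Delta_p\Psi$ for $|x|>R(t)$, provided that
\begin{equation}\label{Eq:cond}
K\eta^{p-1}\le\ve(aR^\theta)^{p-2}\qquad\text{for all }R\in[r^2,1].
\end{equation}

In the same region $\pl_tu=\Delta_pu$. Also $\Psi\le u$ on $|x|=R(t)$ and on $|x|=2$. As $t\downarrow0$, $u\to\eta$ in $L^1(B_2\setminus B_1)$, because $u\le\eta$ and $u$ converges weakly to $\eta$ there. So $(\Psi-u)_+\to0$ in $L^2(B_2)$. Testing with $(\Psi-u-\varsigma)_+$, $\varsigma>0$, now gives $\Psi\le u$. We evaluate this at $|x|=4\rho$ and $t=t_\rho$. Under \eqref{Eq:cond} we obtain
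\begin{equation}\label{Eq:lower}
\osc_{B_r}u(\cdot,t_\rho)\ge a(2\rho)^\theta f(2)\ge c\,a\,r^{2\theta}.
\end{equation}

\emph{Step 4: choice of the parameters.} Let first $p<N$. By \eqref{Eq:fbounds}, $f(Y)\approx1$ and $\theta\le\gm Y^{-\kappa}$. By \eqref{Eq:Y}, we get $\theta\le\gm\ve^{1/\sigma}$ if $p>p_*$, and $\theta\le\gm e^{-c/\ve}$ if $p=p_*$. Choosing $\ve$ to be a small multiple of $\bom_1(r)$, we have $\theta\le\gm/\ln\frac1r$ in both cases. Then $aR^\theta\approx\eta$ for $R\in[r^2,1]$. So \eqref{Eq:cond} holds with $\eta=c\ve$, and the right-hand side of \eqref{Eq:lower} is at least $c\,\bom_1(r)$.

Let now $p=N$. Then $f(Y)\approx\ln Y\approx\ln\frac1\ve$ and $\theta\le\gm/\ln\frac1\ve$. Choose $\ve=\exp\big(-\sqrt{\ln(1/r)}\big)$. There is a constant $\gm_1$ such that $aR^\theta\ge\eta\ve^{\gm_1}$ for $R\in[r^2,1]$. So \eqref{Eq:cond} holds with $\eta=\ve^{2+\gm_1(N-2)}$, if $r$ is small. The right-hand side of \eqref{Eq:lower} is then at least $c\ve^C=c\,\bom_C(r)$.

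In either case $t_\rho\ge1$. The restriction of $u$ to $B_1\times(t_\rho-1,t_\rho]$ is the required solution.\qed

\end{document}
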